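# The isospectral set of the harmonic oscillator is connected

Claude

*Autonomous unpublished manuscript*

## 1. The problem and the result

For real $V\in L^1_{\rm loc}(\mathbb R)$ let $H_V=-d^2/dx^2+V$. If this operator is bounded below, it is in the limit point case at both ends. Given $\mathcal E=\{E_1<E_2<\cdots\}$ with $E_n\to\infty$, put
$$\mathcal M(\mathcal E)=\{V:\operatorname{spec}H_V=\mathcal E\}.$$

Gesztesy and Simon [GS] asked whether $\mathcal M(\{1,3,5,\dots\})$, the isospectral set of $x^2$, is connected. They asked the same for its $C^k$ and $C^\infty$ parts. For general spectra they suggested that there might be one or two components, their test case being $\log(1+|x|)+e^x$ and its reflection.

**Previous results.** McKean–Trubowitz [MT], Levitan [L] and Chelkak–Kargaev–Korotyaev [CKK] treated decaying perturbations of $x^2$. In particular, [CKK] gives connectedness among the potentials $x^2+q$ with $q',xq\in L^2$. This class excludes even the translates of $x^2$. Gesztesy and Simon proved arcwise connectedness on the half-line, by a convexity argument that fails on the line. Eckhardt and Teschl [ET] proved uniqueness theorems for more general discrete spectra. I know of no further progress on connectedness.

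**Theorem.** *Let $\mathfrak X$ be $L^1_{\rm loc}(\mathbb R)$ or $C^k(\mathbb R)$, $0\le k\le\infty$, with its usual local topology. For every $\mathcal E$:*

*(a) $\mathcal M(\mathcal E)\cap\mathfrak X$ is connected.*

*(b) $\mathcal M(\mathcal E)\cap C^\infty$ is dense in $\mathcal M(\mathcal E)\cap\mathfrak X$.*

*(c) $\mathcal M(\mathcal E)$ is nonempty if and only if $\sqrt{E_{n+1}}-\sqrt{E_n}\to0$.*

This answers the question in every class in which it was posed, and shows that a second component never occurs. Part (c) is a by-product. I do not prove the stronger property of arcwise connectedness.

**Method.** The proof shares two features with the approach of Borichev and Sodin [BS] to Marchenko's question. A potential sees a spectral measure only through its Fourier transform on bounded intervals, so the measure is locally flexible. Perturbations of the measure are then controlled by passing to the zeros of an analytic function.

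Here the function is an inner function $\Theta$, and its measure ranges over a convex set. An operator on the line is a factorization $\Theta=\Theta_+\Theta_-$, so the nonlinear part of the problem is the distribution of zeros between two factors. Sections 2–4 settle the smooth case. Sections 5–6 prove (b) and (c).

**Notation.** Put $\langle x\rangle=1+|x|$ and $I_j=[j,j+1)$. For a sequence $v$ indexed by real points, $|v|_j$ is its $\ell^2$ norm on $I_j$. Write $\hat\nu(u)=\int e^{i\lambda u}d\nu(\lambda)$. *Flat* means vanishing to infinite order at $0$. Fix an even Schwartz function $\chi$ with $0\le\chi\le\chi(0)=1$ and Fourier spectrum in $[-1,1]$.

## 2. Preliminaries

### Reduction to Dirac operators

Add a constant so that $E_1>0$, and put $\Lambda=\{0\}\cup\{\pm\sqrt{E_n}\}$. Let $D_a$ be the self-adjoint Dirac operator whose eigenvalue equation is
$$y_1'=iky_1+ay_2,\qquad y_2'=-iky_2+\bar ay_1.\tag{1}$$
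Let $Y^0=W^{1,1}_{\rm loc}$, and $Y^m=C^m$ for $1\le m\le\infty$. Let $\mathcal D^m$ consist of the real $a\in Y^m$ with $\operatorname{spec}D_a=\Lambda$ and $\exp\int_0^xa\in L^2$.

In the variables $y_1\pm y_2$ we have $D_a^2=L^*L\oplus LL^*$, where $L=\partial-a$ and $LL^*=H_{a^2-a'}$. Thus $a\mapsto a^2-a'$ maps $\mathcal D^0$ continuously to $\mathcal M(\mathcal E)$, and $\mathcal D^{k+1}$ to its $C^k$ part.

These maps are onto. Indeed, let $\psi_\pm>0$ solve $\psi''=V\psi$ and be square integrable at $\pm\infty$. Put $\psi=\psi_++\psi_-$. The bounded function $\psi_-/\psi$ has derivative $c/\psi^2$ with $c\ne0$, so $1/\psi\in L^2$. Take $a=-\psi'/\psi$. It therefore suffices to study $\mathcal D^m$.

### Eigenfunctions

For $a\in\mathcal D^0$, choose orthonormal eigenfunctions $e_\lambda=(\alpha_\lambda,\bar\alpha_\lambda)$ with $\alpha_{-\lambda}=\bar\alpha_\lambda$. Regard $\alpha(x)$ as a column vector. Put $G_{\lambda\mu}(x)=\int_{-\infty}^x\langle e_\lambda,e_\mu\rangle$. Then $G$ is real, $0\le G\le I$, and
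$$G'=\alpha\alpha^*+\bar\alpha\alpha^T,\qquad(\lambda-\mu)G_{\lambda\mu}=2\operatorname{Im}(\alpha_\lambda\bar\alpha_\mu).\tag{2}$$
Define
$$\sigma_x=\sum|\alpha_\lambda(x)|^2\delta_\lambda,\qquad\beta_x=\sum\alpha_\lambda(x)^2\delta_\lambda.$$

Their Fourier transforms are entries of the kernel of $e^{iuD_a}$ at $(x,x)$. The free propagator translates the two components in opposite directions. Hence the Dyson series expresses each of $\hat\sigma_x-\delta$ and $\hat\beta_x$, for each sign of $u$, as
$$\sum_{n\ge1}u^{n-1}\int_{[-1,1]^n}\prod_{l=1}^na(x+uy_l)\,d\nu_n(y),\qquad\|\nu_n\|\le\frac1{(n-1)!},\tag{3}$$
with universal measures $\nu_n$. These functions have locally bounded variation in $u$.

Testing against band-limited functions, and then using (2), gives
$$|\alpha(x)|_j\lesssim1,\qquad\|1_{I_j}G(x)1_{I_l}\|\lesssim\langle j-l\rangle^{-1},\tag{4}$$
locally uniformly in $x$. By the Riemann–Lebesgue lemma, far translates of $\sigma_0$ converge vaguely to $d\lambda/2\pi$. So the gaps of $\Lambda$ tend to zero, which is the necessity in (c).

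### Weyl functions

For $k\in\mathbb C_+$, let $\Theta_+(x,k)=y_2/y_1$ for the solution of (1) that is square integrable at $+\infty$. Let $\Theta_-(x,k)=y_1/y_2$ for the one that is square integrable at $-\infty$. Since
$$(|y_1|^2-|y_2|^2)'=-2\operatorname{Im}k\,|y|^2,$$
these solutions are characterized by $|\Theta_\pm|\le1$ for all $x$. For real $a$,
$$\Theta_\pm'=\mp2ik\Theta_\pm+a(1-\Theta_\pm^2).\tag{5}$$
When $x$ is omitted from $\Theta_\pm$, it is $0$.

Subtracting two equations (5) and applying Gronwall's inequality gives
$$|\Theta^a_\pm(k)-\Theta^w_\pm(k)|\le C_{w,R}\big(e^{-2R\operatorname{Im}k}+\|a-w\|_{L^1[-R,R]}\big).\tag{6}$$
The same comparison with formal solutions shows that, for $w\in C_c^\infty$,
$$\Theta^w_\pm(x,k)\sim\pm\frac{w(x)}{2ik}+\sum_{j\ge2}p_j^\pm(x)k^{-j}\tag{7}$$
uniformly as $k\to\infty$ in $\mathbb C_+$. The $p^\pm_j$ are differential polynomials in $w$ without constant term.

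Let $\mathcal I$ be the class of meromorphic inner functions in $\mathbb C_+$ with $A(-\bar k)=\overline{A(k)}$ and $A(0)=1$. Each is a Blaschke product times an *exponential factor* $e^{ick}$, $c\ge0$. All factorizations below are within $\mathcal I$. A real $a\in Y^m$ lies in $\mathcal D^m$ exactly when $\Theta_\pm\in\mathcal I$ and $\{\Theta_+\Theta_-=1\}=\Lambda$.

Call an even measure $\sigma$ on $\Lambda$ *admissible* if every point has positive mass and $\sup_j\sigma(I_j)<\infty$. Convergence of admissible measures means convergence of each mass, with this supremum uniformly bounded. Define $\Theta_\sigma\in\mathcal I$ by
$$\frac{1+\Theta_\sigma(k)}{1-\Theta_\sigma(k)}=-2ik\int\frac{d\sigma(\lambda)}{\lambda^2-k^2}.\tag{8}$$
For $a\in\mathcal D^0$ and $\Theta=\Theta_+\Theta_-$, the Lagrange identity gives
$$\alpha_\lambda(0)^2=\frac{\Theta_-(\lambda)}{|\Theta'(\lambda)|},\qquad G_{\lambda\lambda}(0)=\frac{|\Theta_-'(\lambda)|}{|\Theta'(\lambda)|},\tag{9}$$
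with derivatives in $k$. Since $\Theta(iy)\to0$, it follows that $\Theta=\Theta_{\sigma_0}$.

**Lemma 1.** *(i) If admissible measures $\sigma_n$ converge to an admissible $\sigma$, any factorizations $\Theta_{\sigma_n}=A_nB_n$ have a subsequence converging to a factorization of $\Theta_\sigma$. The convergence is uniform near each compact subset of $\overline{\mathbb C_+}$.*

*(ii) Suppose $a_n\in\mathcal D^0$ converge locally uniformly to $a\in Y^0$, and $\inf_n|\alpha^{(n)}_\lambda(0)|>0$ for each $\lambda$. Then $a\in\mathcal D^0$ and the data (9) converge.*

*Proof.* The functions (8) converge as meromorphic functions on $\mathbb C$. Now (i) follows from $|\Theta_{\sigma_n}|\le|A_n|,|B_n|\le1$ in $\mathbb C_+$, reflection, and Montel's theorem. In (ii), the Weyl functions converge by (6), and (i) applies along subsequences. ∎

### Smoothness as a size condition

Put $\Omega_N=\{\operatorname{Im}k\ge N\log(2+|k|)\}$. Consider a family of analytic functions $f$ with a common polynomial bound on $\operatorname{Im}k\ge1$. Call it **$R$-small**, $0<R\le\infty$, if for each $r<R$ and all large $N$,
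$$\sup_f\sup_{\Omega_N}|k|^{rN}|f(k)|<\infty.$$

Write $f=\int\rho(u)e^{iku}du$, with $\rho$ a distribution supported in $[0,\infty)$. Then the family is $R$-small if and only if the $\rho$ are bounded in $C^\infty(-\infty,R)$. Given the bound on $\rho$, split it by a cutoff between $r$ and $R$. Conversely, shift the inversion contour to $\partial\Omega_N$. The $j$th derivative converges absolutely when $(r-u)N>j+1$.

By (8), a convergent sequence $\Theta_{\sigma_n}$ is therefore $R$-small exactly when the $\hat\sigma_n-\delta$ are flat and bounded in $C^\infty(-R,R)$. Let $\mathcal K$ be the **convex** set of admissible $\sigma$ for which $\hat\sigma-\delta$ is smooth and flat.

We use **Krein's theorem** (see [D]). Real continuous potentials on $[0,\infty)$ correspond bijectively to real even continuous $H$ for which $I+H*$ is strictly positive on every $L^2[0,r]$. The correspondence is
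$$\frac{\Theta_+}{1-\Theta_+}=\int_0^\infty He^{iku}du,\qquad a(x)=-2\Gamma_{2x}(2x),$$
where the transform is distributional and
$$\Gamma_r(u)+\int_0^rH(u-v)\Gamma_r(v)\,dv=H(u).$$
Moreover, $a|_{[0,x]}$ and $H|_{[0,2x]}$ determine each other.

Nonnegativity on a longer interval already implies strict positivity. Otherwise the translates of a null vector would give an infinite-dimensional kernel, contradicting compactness of $H*$. Together with (6) and (7), this yields:

* Smooth flat elements of $\mathcal D^\infty$ correspond bijectively to factorizations $\Theta_\sigma=AB$ with $\sigma\in\mathcal K$ and $A,B$ both $\infty$-small. Write $a[A,B]$ for the potential with $(\Theta_+,\Theta_-)=(A,B)$.
* If such pairs $(A_n,B_n)$ converge pointwise and form an $R$-small family, then $a[A_n,B_n]$ converges in $C^\infty(-R/2,R/2)$.

## 3. Isospectral deformations

### Changing norming constants

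The following flows are classical in origin; compare [MT]. Let $t$ be an even real function on $\Lambda$ with $|t|\le1/3$, regarded as a diagonal matrix. Put $S=e^t-I$. For finitely supported $t$ define
$$\begin{gathered}a^t=a-2\alpha^TS(I+GS)^{-1}\alpha,\\ \alpha^t=e^{t/2}(I+GS)^{-1}\alpha,\qquad G^t=e^{t/2}(I+GS)^{-1}Ge^{t/2}.\end{gathered}\tag{10}$$

**Lemma 2.** *If $a\in\mathcal D^m$, then $a^t\in\mathcal D^m$, with data $\alpha^t,G^t$, and $(a^t)^{t'}=a^{t+t'}$. If $|t(\lambda)|\le\eta\langle\lambda\rangle^{-\kappa}$ with $\eta\le1/3$ and $\kappa\in\{1/6,1/4\}$, then*
$$|\alpha^t-\alpha|_j\lesssim\eta\langle j\rangle^{-\kappa}\log(2+|j|),\tag{11}$$
$$|\alpha^t-\alpha-(t/2-Gt)\alpha|_j\lesssim\langle j\rangle^{-1/4},\tag{12}$$
$$\|G^t-G\|\lesssim\eta,\qquad|\alpha^t_\lambda|\ge c_\lambda>0.\tag{13}$$
*These bounds are uniform in $t$ and locally uniform in $x$. All assertions extend to rapidly decreasing $t$.*

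*Proof.* Put $z=(I+GS)^{-1}\alpha$. By (2),
$$z_\lambda'=i\lambda z_\lambda+(a-2\alpha^TSz)\bar z_\lambda,\qquad\big((I+GS)^{-1}G\big)'=zz^*+\bar zz^T.$$
So the new eigenfunctions are orthonormal. The identity $z=\alpha-GSz$ says that $(z_\lambda,\bar z_\lambda)=(I-\mathcal V)e_\lambda$ for a Hilbert–Schmidt Volterra operator $\mathcal V$. Hence they are complete. The group law follows by substitution.

By (4), $|(GS)^n\alpha|_j\lesssim\big(\eta\langle j\rangle^{-\kappa}\log(2+|j|)\big)^n$ for $n\le4$. In particular $(GS)^4\alpha\in\ell^2$. Since $\|GS\|\le1/2$, the formula
$$z=\sum_{n<4}(-GS)^n\alpha+(I+GS)^{-1}(GS)^4\alpha$$
gives $|z|_j\lesssim1$. Using $z=\alpha-GSz$ once gives (11), and using it twice gives (12).

The bound on $G^t$ is immediate. Along $\varepsilon t$ we have $\dot\alpha=(t/2-Gt)\alpha$, so (2) and (11) give $|\dot\alpha_\lambda|\le C_\lambda|\alpha_\lambda|$. This proves (13). For rapidly decreasing $t$, truncate and use Lemma 1. ∎

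**Lemma 3.** *Let $a\in\mathcal D^m$, $j\le m$, and $a^{(l)}(0)=0$ for $l<j$. A finitely supported flow followed by an arbitrarily small translation makes all derivatives of order $\le j$ vanish at $0$. The change in finitely many $\alpha_\lambda(0)$ can be made arbitrarily small. If $j\ge1$, so can the change in any given norm $C^{j-1}[-R,R]$.*

*Proof.* Let $K,y$ be large, and let $q$ be a real polynomial of degree at most $j$. For $K\le\lambda\le2K$ put
$$v_\lambda=e^{2i\lambda y/K}\frac{\alpha_\lambda(0)^2}{|\alpha_\lambda(0)|^2},\qquad S_{\pm\lambda}=K^{-j-1}\operatorname{Re}\big(q(2i\lambda/K)v_\lambda\big).$$
Put $S=0$ elsewhere. On the support of $S$ we have $\|\partial^l\alpha\|\lesssim K^{l+1/2}$ and $\|\partial^lG\|\lesssim K^l$. So, for bounded $q$ and $l\le j$, we have $\partial^l(a^t-a)=O(K^{l-j})$ locally uniformly. By (1) and (10),
$$\big(K^{j-l}\partial^la^t(y/K)\big)_{l\le j}=\big(K^{j-l}a^{(l)}(y/K)\big)_{l\le j}-4\mathcal Qq+O(1/K).\tag{14}$$
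Here $\mathcal Q$ is the matrix of the quadratic form
$$\frac1{2K}\sum_{K\le\lambda\le2K}|\alpha_\lambda(0)|^2\Big(|q(2i\lambda/K)|^2+\operatorname{Re}\big(q(2i\lambda/K)^2v_\lambda^2\big)\Big).$$
Along a sequence $K\to\infty$ independent of $y$, this form converges to
$$\frac1{4\pi}\int_1^2\Big(|q(2i\xi)|^2+\operatorname{Re}\big(q(2i\xi)^2e^{4iy\xi}b(\xi)\big)\Big)d\xi$$
for some bounded function $b$.

Fix $y$ so large that the limit is positive definite. The first vector on the right of (14) is bounded in $K$. By Brouwer's theorem, (14) therefore has a zero $q$ in a fixed ball for all large $K$ in the sequence. Now translate by $y/K$. ∎

Apply Lemma 3 for $j=0,1,2,\dots$ with summably small changes, and use Lemma 1(ii). Since components are closed, **every component of $\mathcal D^\infty$ contains a flat potential**.

### Moving zeros

**Lemma 4.** *Moving a finite symmetric set of zeros between $A$ and $B$ does not change the component of $a[A,B]$ in $\mathcal D^\infty$.*

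*Proof.* For $\zeta\in\mathbb C_+$ put
$$\theta=\Theta_-(x,\zeta),\qquad U=\begin{pmatrix}1&\theta\\\bar\theta&1\end{pmatrix}.$$
The classical Darboux matrix $U\operatorname{diag}(k-\bar\zeta,k-\zeta)U^{-1}$ maps solutions of (1) to solutions with the possibly complex potential
$$\mathfrak D_\zeta a=a-\frac{4\theta\operatorname{Im}\zeta}{1-|\theta|^2}.\tag{15}$$
By the Schwarz lemma it preserves the conditions $|\Theta_\pm|\le1$, so it maps Weyl solutions to Weyl solutions. It is invertible for real $k$, so it preserves the spectrum. If $\theta(0)=0$, it moves the factor $(k-\zeta)/(k-\bar\zeta)$ from $\Theta_-$ to $\Theta_+$.

For $\zeta=i\kappa$ the new potential is real and $\Theta_\pm(k=0)$ changes sign. Hence $-\mathfrak D_{i\kappa}$ preserves $\mathcal D^\infty$. By (6) and (7), differentiated using (5), we have $2\kappa\theta\to a$ in $C^\infty$ as $\kappa\to\infty$. Thus $-\mathfrak D_{i\kappa}a\to a$, and $-\mathfrak D_{i\kappa}$ preserves components.

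For $\zeta\notin i\mathbb R$ use $\mathfrak D_{-\bar\zeta}\mathfrak D_\zeta$. The two steps commute, because their product matrix is the unique monic quadratic polynomial with the prescribed kernels at $\pm\zeta,\pm\bar\zeta$. Complex conjugation interchanges the steps, so the resulting potential is real. It depends continuously on $\zeta\in\mathbb C_+$ and equals $(-\mathfrak D_{i\kappa})^2a$ at $\zeta=i\kappa$. It therefore lies in $\mathcal D^\infty$, in the component of $a$. ∎

## 4. The smooth case

For $A\in\mathcal I$ with exponential factor $e^{ick}$, put
$$d_A(k)=2c\operatorname{Im}k+\sum_{A(\zeta)=0}\frac{4\operatorname{Im}k\operatorname{Im}\zeta}{|k-\bar\zeta|^2}.$$
Then $|A|^2\le e^{-d_A}$. Conversely, the mean of $-\log|A|$ over the disc with centre $k$ and radius $\frac12\operatorname{Im}k$ is at most $Cd_A(k)$. Both bounds are checked factor by factor. So, up to an absolute factor in $R$, being $R$-small is equivalent to
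$$d_A(k)\ge RN\log|k|-C_N\quad\text{on }\Omega_N,\text{ for all large }N.\tag{16}$$

We split zeros as in Hoffman's factorization theorem [H]. In each strip $2^l\le\operatorname{Im}\zeta<2^{l+1}$, list the zeros of $\Theta$ with $\operatorname{Re}\zeta\ge0$ by increasing real part, with multiplicity. Assign them alternately to the two factors, and assign $-\bar\zeta$ with $\zeta$. Split the exponential factor equally. Call this the *balanced factorization*.

In strip $l$, the contribution of $\zeta$ to $d_\Theta(x+iy)$ is comparable to
$$\frac{y2^l}{(x-\operatorname{Re}\zeta)^2+(y+2^l)^2}.$$
This is unimodal in $\operatorname{Re}\zeta$, so its alternating sums are bounded by twice its maximum. That maximum is at most $\min(y2^{-l},2^l/y)$, whose sum over $l$ is bounded. Hence each balanced factor $A$ satisfies
$$d_A\ge c\,d_\Theta-C\tag{17}$$
with absolute constants. The same holds after deleting all zeros in a box $|\operatorname{Re}\zeta|\le r$, $\operatorname{Im}\zeta<2^l$. In particular, the balanced factors of an $R$-small family are $cR$-small.

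**Lemma 5.** *Let $\sigma_n\to\sigma$ be admissible, $\Theta_n=\Theta_{\sigma_n}$, and $\Theta=\Theta_\sigma=AB$. Suppose $A$, $B$ and $\{\Theta_n\}$ are $R$-small, and that either*

*(i) $\Theta$ has no exponential factor and $A$ has no zeros on $i\mathbb R_+$, or*

*(ii) $\Theta_n=\Theta$, and $A,B$ have equal exponential factors.*

*Then, along a subsequence, there is a $cR$-small family of factorizations $\Theta_n=A_nB_n$ converging to $(A,B)$. Each differs from the balanced one by moving finitely many zeros.*

*Proof.* Take boxes as above exhausting $\mathbb C_+$. Fix one, and call the zeros of $\Theta$ in its closure *inner*. For large $n$, call the corresponding nearby zeros of $\Theta_n$ inner too. Distribute these as in $(A,B)$. The hypotheses allow this to be done symmetrically.

Distribute all remaining, *outer*, zeros and the exponential factor as in the balanced factorization. Estimate (17) holds for the outer parts up to the contribution of inner zeros of $\Theta_n$ outside the box. To eliminate such zeros, choose the vertical sides to avoid the zeros of $\Theta$. In case (i), also multiply all strip heights by a common factor so that their boundaries avoid these zeros. In case (ii), simply take the inner zeros to be those in the box itself.

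The set $\{\operatorname{Im}k\ge1,\ d^{\rm in}_\Theta\ge1\}$ is compact. Choose $n$ so large that $d_{\Theta_n}\ge d_\Theta-1$ there and $d^{\rm in}_{B_n}\le d^{\rm in}_B+1$ everywhere. Considering this set and its complement separately, we obtain for $\operatorname{Im}k\ge1$
$$d_{A_n}\ge c\big(d_{\Theta_n}-d^{\rm in}_{B_n}\big)-C\ge c\min(d_A,d_{\Theta_n})-C'.$$
The same argument applies to $B_n$. This proves smallness by (16).

Convergence is clear in case (ii). In case (i), if $n$ increases fast enough, the inner products converge to $A$ and $B$. The outer part of $\Theta_n$ then tends to $1$, and so do its divisors in $\mathcal I$. ∎

In case (i), "balanced" is understood with the rescaled strips. This does not affect (17).

**Proposition 6.** *$\mathcal D^\infty$ is connected.*

*Proof.* Let $a$ be flat, with measure $\sigma\in\mathcal K$ and exponential factors $e^{ic_\pm k}$. By Krein's theorem, $a=0$ on $[-c_-/2,c_+/2]$. Translating to the midpoint equalizes these factors and preserves $\sigma$ and flatness.

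Lemmas 5(ii) and 4 now put $a$ in the component of the potential given by the balanced factorization of $\Theta_\sigma$. Thus all flat potentials with measure $\sigma$ lie in one component $C(\sigma)$. By Lemma 3, every component has this form.

Let $\mathcal U\subset\mathcal D^\infty$ be open and closed, and let $\sigma^\tau$, $0\le\tau\le1$, be a segment in $\mathcal K$. The balanced factors of the $\Theta_{\sigma^\tau}$ form an $\infty$-small family. If $\tau_n\to\tau$, a subsequence of the corresponding potentials therefore converges in $C^\infty$ to a flat potential with measure $\sigma^\tau$.

So $\{\tau:C(\sigma^\tau)\subset\mathcal U\}$ and its complement are both closed, and one of them is empty. Since $\mathcal K$ is convex, $\mathcal U$ is empty or all of $\mathcal D^\infty$. ∎

## 5. Perturbing the measure

The next lemma plays the role of Nazarov's construction in [BS, Appendix C], with the support now prescribed.

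**Lemma 7.** *Suppose the gaps of $\Lambda$ tend to zero. Then $\mathcal K\ne\emptyset$. If $\sigma$ is admissible and $\Theta_\sigma$ is $R$-small, there are $\sigma_n\in\mathcal K$ with $\sigma_n\to\sigma$ and $\{\Theta_{\sigma_n}\}$ $R$-small.*

*Proof.* **A measure with smooth transform.** Let $J_\lambda$ be the interval of points nearest to $\lambda\in\Lambda$. Put $\mathcal Pf=\sum(\int_{J_\lambda}f)\delta_\lambda$. Choose an even Schwartz function $\phi$ with $\hat\phi=1$ on $[-1,1]$, and put $\phi_r(x)=r\phi(rx)$. Let $\chi_j$ be a smooth even dyadic partition of unity. Define
$$\Pi\nu=\sum_{j\ge j_0}\chi_j\,(\phi_{r_j}*\nu).$$
If $j_0$ is large and $r_j\to\infty$ slowly enough, then $\Pi(\mathcal P-I)$ has norm at most $1/10$ on $L^\infty$. So the equation $f+\Pi(\mathcal Pf-f)=1/2\pi$ has a positive even bounded solution.

The measure $\sigma_*=\mathcal Pf$ is admissible. With $\nu=\mathcal Pf-f$,
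$$\sigma_*-\frac{d\lambda}{2\pi}=(\text{a compactly supported measure})+\sum_{j\ge j_0}\chi_j(\nu-\phi_{r_j}*\nu).$$
The measure $\nu-\phi_{r_j}*\nu$ is uniformly translation bounded and has no spectrum in $(-r_j,r_j)$. Hence every derivative of the transform of the $j$th term is $O(2^{-jN})$ on $[-r_j/2,r_j/2]$, for all $N$. Therefore $M_*=\hat\sigma_*-\delta$ is smooth.

**Gluing.** Write $\hat\sigma=\delta+M$, and put
$$\sigma_n'=\chi(\lambda/n)\sigma+(1-\chi(\lambda/n))\sigma_*.$$
Then $M_n=\hat\sigma_n'-\delta$ is $M_*$ plus a mollification of $M-M_*$. It is smooth on $\mathbb R$ and tends to $M$ in $C^\infty(-R,R)$.

**Restoring flatness.** Let $\xi$ be an even cutoff with small support, equal to $1$ near $0$. By contraction, the equation
$$v_n+\xi\,(M_n*v_n)=\xi\,(M-M_n)$$
has an even solution $v_n\in C_c^\infty$, and $v_n\to0$ in $C^\infty$. For large $n$, the measure $\sigma_n=(1+\hat v_n)\sigma_n'$ is admissible. Its transform $\delta+M_n+v_n+M_n*v_n$ equals $\delta+M$ near $0$. These measures have the required properties.

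The same correction, with $(M_n,M)$ replaced by $(M_*,0)$, shows that $\mathcal K\ne\emptyset$. Indeed, $\|v\|_1<1$ once the support of $\xi$ is small enough. ∎

Balanced factorization now completes the proof of (c).

## 6. Density of smooth potentials

Fix $m<\infty$. We will smooth a potential on a long interval using the flows (10). Their linearization can be very degenerate: at an even Schrödinger potential, it produces only odd perturbations. We first remove this obstruction.

### Nondegeneracy

Write $u_l(g)=\max_{[l,l+1]}|g|$. Define
$$n_j=\inf_g\sum_\lambda\frac{|\operatorname{Re}(\alpha_\lambda(0)^2g(\lambda))|}{\langle\lambda-j\rangle^4},$$
where $g$ ranges over entire functions of exponential type at most $T$ with $u_j(g)=1$ and $u_l(g)\le\langle l-j\rangle$ for all $l$. Call $a$ **$T$-nondegenerate** if $\liminf_{j\to+\infty}j^{1/5}n_j>0$.

A change of $\alpha(0)$ bounded as in (11) with $\kappa=1/4$ changes $n_j$ by $o(j^{-1/5})$. So finitely supported flows preserve nondegeneracy. Integration by parts in (1) gives
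$$\alpha_\lambda(x)=\alpha_\lambda(0)\big(e^{i\lambda x}+O(\langle\lambda\rangle^{-1})\big).\tag{18}$$
Hence translation by $x$ preserves nondegeneracy with $T$ reduced by $2|x|$.

**Proposition 8.** *For every $T$, the $T$-nondegenerate potentials are dense in $\mathcal D^m$.*

*Proof.* Put $f_l=l(4T+3)$ for $1\le l\le31$, and $f=f_{31}+1$. For small $p\in\mathbb R^{31}$ set
$$h(\lambda)=\omega_L(\lambda)\sum_lp_l\cos f_l\lambda,\qquad\omega_L(\lambda)=\int_1^L\chi(\lambda/K)K^{-7/6}dK.$$
Then $h$ has type at most $f$, and $|h|+|h'|\lesssim|p|\langle\lambda\rangle^{-1/6}$. Also $\omega_\infty=c|\lambda|^{-1/6}+O(|\lambda|^{-2})$ at infinity, with $c>0$. For $L<\infty$ consider $a^{\varepsilon h}$, $0\le\varepsilon\le1$. The estimates below are uniform in $L$ and $\varepsilon$, and locally uniform in $x$.

**Step 1: a local bound.** By the Dyson series, the kernel of $\chi(D_a/K)$ is an even approximate identity plus a bounded kernel supported in $|x-y|\le1/K$. Applying it to $1_{(-\infty,x)}e_\lambda$ gives $\sum_\mu G_{\lambda\mu}\alpha_\mu=\alpha_\lambda/2$. Here and below, conditionally convergent sums are taken with the factor $\chi(\mu/K)$, $K\to\infty$.

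Put $h[\lambda,\mu]=(h(\lambda)-h(\mu))/(\lambda-\mu)$. Using (2), the flow becomes
$$\dot a(x)=-2\int h\,d\beta_x,\qquad\dot\alpha_\lambda=-iP(\lambda)\alpha_\lambda+iQ(\lambda)\bar\alpha_\lambda,\tag{19}$$
where
$$P(\lambda)=\int h[\lambda,\mu]\,d\sigma_x(\mu),\qquad Q(\lambda)=\int h[\lambda,\mu]\,d\beta_x(\mu).$$
Thus $\dot\beta_x=-2iP\beta_x+2iQ\sigma_x$.

Let $[\nu]_{r,\theta}$ be the best constant in
$$\Big|\int g\,d\nu\Big|\le C\int|g|\langle\lambda\rangle^{-\theta}d\lambda$$
for Schwartz functions $g$ with spectrum in $[-r,r]$. At $\varepsilon=0$, the bounded variation in (3) makes $[\beta_x]_{r,1}$ and $[\sigma_x-d\lambda/2\pi]_{r,1}$ finite. By (11) and the Plancherel–Pólya inequality, $[\beta_x]_{r,1/7}$ stays bounded along the flow, for every $r$.

Both $P$ and $Q$ have type at most $f$, and
$$|h[\lambda,\mu]|\lesssim\frac{\langle\lambda\rangle^{-1/6}+\langle\mu\rangle^{-1/6}}{\langle\lambda-\mu\rangle}.$$
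Pairing $\mu$ with $-\mu$ gives $|P|\lesssim\langle\lambda\rangle^{-1/7}$. For $0<\theta\le5/7$ we also get $|Q|\lesssim[\beta_x]_{f+1,\theta}\langle\lambda\rangle^{-\theta-1/7}$. Consequently
$$[\dot\beta_x]_{r,\theta+1/7}\lesssim[\beta_x]_{r+f+1,\theta}.$$
Five iterations bound $[\beta_x]_{r,6/7}$. Since $6/7+1/6>1$, equation (19) bounds $a^{\varepsilon h}$ in $L^\infty_{\rm loc}$.

**Step 2: regularity.** Let $(s_0,q)=(1,1)$ if $m=0$, and $(m,\infty)$ otherwise. Put $\mathcal B^0=L^\infty_{\rm loc}$. For $s>0$, let $\mathcal B^s$ be its intersection with the local Besov space $B^s_{q,\infty}$. These are translation-invariant algebras, and $a\in\mathcal B^{s_0}$.

Suppose the $a^{\varepsilon h}$ are bounded in $\mathcal B^s$, and let $g=\chi(\lambda/K)\cos f_l\lambda$. The transform of $g$ is supported in $[-f,f]$, vanishes near $0$, and has $L^1$ norm $O(1)$. That of $\lambda g$ has $L^1$ norm $O(K)$. By (3), $\int g\,d\beta_x$ and $\int g\,d\sigma_x$ are therefore $O(1)$ in $\mathcal B^s$, and
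$$\partial_x\int g\,d\beta_x=2i\int\lambda g\,d\beta_x+2a^{\varepsilon h}\int g\,d\sigma_x$$
is $O(K)$ there. By interpolation, $\int g\,d\beta_x=O(K^{1/7})$ in $\mathcal B^{s+1/7}$. Integrating against $K^{-7/6}dK$ gives $a^{\varepsilon h}-a=O(|p|)$ in $\mathcal B^{s+1/7}$.

Iterate up to $s=s_0$. The space $\mathcal B^{s_0+1/7}$ embeds compactly in $Y^m$. So, along a sequence $L\to\infty$, the $a^h$ converge to some $a_p$. By (13) and Lemma 1, $a_p\in\mathcal D^m$. Moreover $a_p\to a$ as $p\to0$.

**Step 3: almost every $a_p$ is nondegenerate.** At $\varepsilon=0$ we have
$$Q=O(\langle\lambda\rangle^{-5/7}),\qquad P=-\tfrac12\omega_L\sum_lp_l\sin f_l\lambda+O(\langle\lambda\rangle^{-5/7}).$$
The main term of $P$ is the contribution of $d\lambda/2\pi$. By (12), the data of $a_p$ at $x=0$ satisfy
$$(\alpha^p_\lambda)^2=\alpha_\lambda^2\Big(1+i\omega_\infty(\lambda)\sum_lp_l\sin f_l\lambda\Big)+\text{error},$$
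where the error has $\ell^1(I_j)$ norm $O(\langle j\rangle^{-1/4})$.

Suppose $n_j<j^{-1/5}$ for both $p$ and $\tilde p$, with witnesses $g$ and $\tilde g$. Put
$$F=\Big(\operatorname{Im}(g\bar{\tilde g})+cj^{-1/6}\operatorname{Re}(g\bar{\tilde g})\sum_l(p_l-\tilde p_l)\sin f_l\lambda\Big)\chi(\lambda-j).$$
The inequality $|\operatorname{Im}(z\bar w)|\le|\operatorname{Re}z||w|+|z||\operatorname{Re}w|$ gives $\int|F|\,d\sigma_0\lesssim j^{-1/5}$. Since $F$ is band-limited and $[\sigma_0-d\lambda/2\pi]_{r,1}<\infty$, it follows that $\|\hat F\|_\infty\lesssim j^{-1/5}$.

The terms of $F$ have disjoint spectra, centred at $0$ and $\pm f_l$. Therefore
$$|p-\tilde p|\,\sup_{\mathbb R}|g\tilde g\,\chi(\cdot-j)|\lesssim j^{1/6-1/5}=j^{-1/30}.$$
The supremum is bounded below, because the functions $g(\cdot+j)$ range over a compact family of nonzero entire functions.

Hence $\{p:n_j<j^{-1/5}\}$ has outer measure $O(j^{-31/30})$. The Borel–Cantelli lemma finishes the proof. ∎

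### Smoothing

The *$R$-topology* on $\mathcal D^m$ is generated by the $Y^m[-R,R]$ norm and the individual data (9). By (1), (2) and (10), finitely supported flows are continuous in it. Translation by $x$ is continuous from the $(R+|x|)$-topology to the $R$-topology.

**Proposition 9.** *Suppose $a\in\mathcal D^m$ is $2R$-nondegenerate and $a^{(l)}(0)=0$ for $l\le m$. Then $a$ lies in the closure of $\mathcal D^\infty$ in the $cR$-topology, for an absolute $c>0$.*

*Proof.* Put $J=[-R,R]$ and
$$\|t\|_X^2=\sum_j\langle j\rangle^{1/2}\sup_{I_j}|t|^2.$$

**Step 1: the linear problem.** Let $t$ be finitely supported with $\|t\|_X$ small. Let $v$ be real with $\|v-a\|_{W^{1,1}(J)}\le1$. Solve
$$z_\lambda'=i\lambda z_\lambda+v\bar z_\lambda,\qquad z_\lambda(0)=\alpha^t_\lambda(0).$$
We claim that there are a constant $C$ and a finite-dimensional normed space $W\subset C_c^\infty((-R,R)\setminus\{0\})$, independent of $t$ and $v$, with the following property. Every real $q\in W^{1,1}(J)$ lies in the $L^2(J)$ closure of
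$$\Big\{-2\sum r_\lambda z_\lambda^2-e:\ \|r\|_X+\|e\|_W\le C\|q\|_{W^{1,1}}\Big\},\tag{20}$$
where $r$ is real, even and finitely supported, and $e\in W$.

Take a real $g\in L^2(J)$. Write $\|g\|_-$ for its $H^{-9/20}(\mathbb R)$ norm, and put
$$b_l=\sum_{\lambda\in I_l}\Big|\int g\operatorname{Re}z_\lambda^2\Big|.$$
Extension by zero maps $W^{1,1}(J)$ into $H^{9/20}(\mathbb R)$. By Hahn–Banach, it therefore suffices to prove
$$\|g\|_-^2\lesssim\sum_l\langle l\rangle^{-1/2}b_l^2+\|g\|_{W^*}^2.\tag{21}$$

Let $\tilde g(\lambda)=\int ge^{2i\lambda x}dx$ and $u_l=u_l(\tilde g)$. Call $j$ a *peak* if $u_l\le\langle l-j\rangle u_j$ for all $l$. For any $l$, an index $j$ maximizing $u_j/\langle l-j\rangle$ is a peak, and $u_l\le u_j/\langle l-j\rangle$. Thus
$$\|g\|_-^2\lesssim\sum_{j\text{ peak}}\langle j\rangle^{-9/10}u_j^2.$$

As in (18), the function $z_\lambda^2-z_\lambda(0)^2e^{2i\lambda x}$ is $O(|z_\lambda(0)|^2/\langle\lambda\rangle)$, and its derivative is $O(|z_\lambda(0)|^2)$. Its $H^{9/20}(J)$ norm is therefore $O(|z_\lambda(0)|^2\langle\lambda\rangle^{-11/20})$. Nondegeneracy holds uniformly for the $\alpha^t$, by (11). Using symmetry for negative $j$, we obtain at all peaks with $|j|>j_0$
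$$\langle j\rangle^{-9/20}u_j\lesssim\langle j\rangle^{-1/4}\sum_l\frac{b_l}{\langle l-j\rangle^4}+\langle j\rangle^{-4/5}\|g\|_-.$$
Square and sum. For large $j_0$ the last term is absorbed.

The functions $1_Je^{2i\lambda x}$ with $|\lambda|\le j_0+1$ form a compact set in $H^{9/20}$. Since $9/20<1/2$, their real and imaginary parts can be approximated uniformly, to any accuracy, from a finite-dimensional $W$ as above. The remaining peaks then contribute at most $\eta\|g\|_-^2+C\|g\|_{W^*}^2$, with $\eta$ as small as we wish. This proves (21).

**Step 2: reaching a smooth function on $J$.** Choose a smooth flat $w_0$, close to $a$ in $Y^m(J)$, with $xw_0(x)<0$ for small $x\ne0$. Put $q=w_0-a$.

For large $n$, start with $t_0=0$ and $v_0=a$. Given $(t_l,v_l)$, choose $(r_l,e_l)$ in (20) approximating $q$ within $1/n$, and set
$$t_{l+1}=t_l+r_l/n,\qquad v_{l+1}=v_l+(q+e_l)/n.$$
If $q$ is small, the hypotheses of Step 1 hold for all $l\le n$.

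Let $\delta_l=\|a^{t_l}-v_l\|_{L^2(J)}$. The difference $d=\alpha^{t_l}-z$ satisfies
$$d_\lambda(x)=\int_0^xe^{i\lambda(x-y)}\big(a^{t_l}\bar d_\lambda+(a^{t_l}-v_l)\bar z_\lambda\big)dy.$$
By (18) for $z$ and the Plancherel–Pólya inequality, the source term has $\ell^2$ norm $O(\delta_l)$. As long as $\delta_l\le1$, Gronwall's inequality gives $\sup_J\|d\|_{\ell^2}\lesssim\delta_l$.

By (10), (11) and the group law, uniformly on $J$,
$$a^{t_{l+1}}=a^{t_l}-\frac2n\sum_\lambda r_{l,\lambda}(\alpha^{t_l}_\lambda)^2+O(n^{-2}).$$
Replacing $\alpha^{t_l}$ by $z$ costs $O(\delta_l/n)$, by Cauchy–Schwarz. Hence $\delta_{l+1}\le(1+C/n)\delta_l+C/n^2$, and $\delta_n=O(1/n)$.

Along a subsequence, the endpoints $a^{t_n}$ converge in $L^2(J)$ to $w=w_0+e$, where $e\in W$ and $\|e\|\lesssim\|q\|$. By (13) and Lemma 1, we may assume that their Weyl functions converge to a factorization $AB=\Theta_\sigma$ with $\sigma$ admissible. Its data (9) differ from those of $a$ by $O_\lambda(\|q\|)$.

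Extend $w$ to an element of $C_c^\infty$. By (6),
$$A-\Theta^w_+,\quad B-\Theta^w_-=O(e^{-2R\operatorname{Im}k}).\tag{22}$$
Since $w$ is flat, $A$ and $B$ are $2R$-small.

**Step 3: making the potential smooth everywhere.** Equation (5) gives
$$\Theta_+^w(0,i\kappa)=-\int_0^\infty e^{-2\kappa x}w\,\big(1-(\Theta_+^w)^2\big)dx.$$
The sign of $w$ near $0$, together with (22), shows that $A(i\kappa)\ge e^{-\eta\kappa}$ for every $\eta>0$ and all large $\kappa$. The same holds for $B$. So neither has an exponential factor, and $A$ has finitely many zeros on $i\mathbb R_+$. Move these zeros to $B$, obtaining $(A',B')$.

Lemmas 7 and 5(i) give potentials in $\mathcal D^\infty$ whose Weyl functions tend to $(A',B')$. They are bounded in $C^\infty(-2cR,2cR)$, for an absolute $c>0$. Apply to them the finitely many transformations $-\mathfrak D_{i\kappa}$ corresponding to the moved zeros. Boundedness persists in (15), because
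$$(1-\theta^2)'=4\kappa\theta^2-2a\theta(1-\theta^2)$$
keeps $1-\theta^2$ locally bounded below.

The resulting Weyl functions tend to $(A,B)$. By (6), (22) and Krein's local uniqueness, the resulting potentials tend to $w$ in $C^\infty[-cR,cR]$. Their data (9) converge by Lemma 1. Finally, let $q\to0$ in $Y^m(J)$. ∎

### End of the proof

Let $a\in\mathcal D^m$ and $R>0$. Choose $R'$ with $cR'\ge R+1$. By Proposition 8 we may replace $a$ by an arbitrarily close $(2R'+2)$-nondegenerate potential.

Lemma 3 gives a composition $\Psi$ of finitely many flows and translations, of total length less than $1$, such that $\Psi a$ vanishes through order $m$ at $0$. This potential is $2R'$-nondegenerate. By Proposition 9, it is a limit of elements of $\mathcal D^\infty$ in the $(R+1)$-topology. Applying $\Psi^{-1}$ approximates $a$ in $Y^m[-R,R]$.

Thus $\mathcal D^\infty$ is dense in $\mathcal D^m$, which proves (b). By Proposition 6, every $\mathcal D^m$ is therefore connected, which proves (a). ∎
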